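\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\p{\partial}
\def\N{\mathcal{N}}
\def\la{\langle}
\def\ra{\rangle}

\title{Emergence of solitary waves from localized data\\
in Fermi--Pasta--Ulam--Tsingou chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\footnotesize
\begin{tabularx}{0.8\textwidth}{lX}
{\bf Keywords:} & FPUT chain, solitary wave, failure of decay, Liouville theorem\\
{\bf MSC2020:} & primary 37K60, secondary 37K40, 35Q53
\end{tabularx}
\end{center}

\begin{abstract}
We prove that an infinite Fermi--Pasta--Ulam--Tsingou chain whose potential has a non-zero cubic term never disperses a localized disturbance. If finitely many particles are displaced or set in motion, in any way, the solution does not tend to zero in the supremum norm. If the disturbance is small, an exact supersonic solitary wave appears along a sequence of times. Neither integrability nor closeness of the data to a solitary wave is assumed.

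The proof combines a Kato type blow-up lemma, a Liouville theorem for solutions of the Korteweg--de Vries equation confined to a half-plane, and a convexity property of the path of the leading wave.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the long time behaviour of the Fermi--Pasta--Ulam--Tsingou (FPUT) chain $\ddot q_n=V'(q_{n+1}-q_n)-V'(q_n-q_{n-1})$. In terms of the strains $r_n=q_{n+1}-q_n$ and the velocities $p_n=\dot q_n$, its Cauchy problem is
\begin{equation}\label{fput}
\left\{
\begin{aligned}
&\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=V'(r_n)-V'(r_{n-1}), && n\in\Z,\ t>0,\\
&r_n(0)=r_n^0,\qquad p_n(0)=p_n^0, && n\in\Z .
\end{aligned}
\right.
\end{equation}
We assume throughout that
\begin{equation}\label{V}
V\in C^4(\R),\qquad V(0)=V'(0)=0,\qquad V''(0)=1,\qquad V'''(0)=2 .
\end{equation}
Any potential with $V''(0)>0$ and $V'''(0)\ne0$ takes this form after subtracting an affine function and rescaling $t$ and $q$. The basic example is the $\alpha$-chain $V'(r)=r+r^2$ of \cite{FPU}. The speed of sound is $1$. We ask whether a localized disturbance can disperse completely, or whether it must produce a solitary wave.

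\begin{definition}
A localized solution of \eqref{fput} is a solution $(r,p)\in C^1([0,\infty);\ell^2\times\ell^2)$ with $\sum_n e^{|n|}(|r_n^0|+|p_n^0|)<\infty$.
\end{definition}

By Gronwall's inequality this sum stays finite at later times. The quantities $\sum r_n$, $\sum p_n$ and the energy $\sum(p_n^2/2+V(r_n))$ are conserved. In particular, data which are small in $\ell^2$ give global solutions which stay small.

The remainder of this section reviews earlier work and states the results. Section~\ref{sec:lemmas} contains two lemmas on integral and difference inequalities, and the theorems are proved in Section~\ref{sec:proof}.

\subsection{Dispersion vs. solitary waves}

In the harmonic chain every localized solution decays like $t^{-1/3}$ or faster. Zabusky and Kruskal \cite{ZK} observed numerically that, for the Korteweg--de Vries (KdV) equation which governs long waves in the $\alpha$-chain, an initial profile breaks up into solitons. For KdV and for the Toda chain this is explained by inverse scattering, since solitons correspond to eigenvalues of a Lax operator. Even data of size $\e$ can create a KdV soliton, which separates from the radiation after a time of order $\e^{-3}$; see Ifrim, Koch and Tataru \cite{IKT}.

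A general chain has no Lax operator. The closest results that we know are listed below.

\begin{center}\footnotesize
\begin{tabularx}{\textwidth}{XXX}
\toprule
Authors & Setting & Conclusion\\
\midrule
Friesecke, Wattis \cite{FW}; Friesecke, Pego \cite{FP1} & anharmonic chains & solitary waves exist\\
\midrule
Friesecke, Pego \cite{FP2}; Mizumachi \cite{M1,M2} & data close to one or several small solitary waves & asymptotic stability\\
\midrule
Schneider, Wayne \cite{SW}; Hong, Kwak, Yang \cite{HKY} & data of height $\e^2$ and width $\e^{-1}$ & KdV approximation for $t\lesssim\e^{-3}$\\
\midrule
Mielke, Patz \cite{MP} & $V'(r)=r+O(|r|^\beta)$ with $\beta>4$, small $\ell^1$ data & dispersive decay\\
\midrule
Kr\"uger, Teschl \cite{KT} & Toda chain, decaying data & resolution into solitons outside the sound cone\\
\bottomrule
\end{tabularx}
\end{center}

For global existence and blow-up with large data, see Teschl and Zand \cite{TZ}. In the non-integrable case, the stability theorems produce a solitary wave when one is essentially present in the data, while the approximation theorems cover a finite time. As far as we know, it has been open whether a solitary wave comes out when, for instance, one particle of the $\alpha$-chain receives a small kick.

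We recall from \cite[Theorem 1.1]{FP1} that for $c>1$ close to $1$ there is a solitary wave $r_n(t)=R_c(n-ct)$ with $R_c$ even, and that with $c_h:=1+h^2/6$,
\begin{equation}\label{FP}
h^{-2}R_{c_h}\Big(\frac{x}{2h}\Big)\longrightarrow Q(x):=\frac12\operatorname{sech}^2\frac x2
\quad\text{in $H^1(\R)$ as $h\to0$.}
\end{equation}

\subsection{Chains with localized data}

Our condition on the data is
\begin{equation}\label{sign}
\sum_n r_n^0+\Big|\sum_n p_n^0\Big|\ge0,\qquad (r^0,p^0)\neq(0,0).
\end{equation}
If only finitely many particles are displaced or moving at time $0$, then $\sum r_n^0=0$. So \emph{every} non-trivial disturbance of this kind satisfies \eqref{sign}.

\begin{theorem}\label{thm1}
Assume \eqref{V}. Every localized solution of \eqref{fput} whose data satisfy \eqref{sign} obeys
\[
\limsup_{t\to\infty}\|(r,p)(t)\|_{\ell^\infty}>0 .
\]
\end{theorem}

This follows at once from the next statement.

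\begin{theorem}\label{thm2}
Assume \eqref{V}. There is $\delta>0$, depending only on $V$, with the following property. Let $(r,p)$ be a localized solution whose data satisfy \eqref{sign}, and suppose that
\begin{equation}\label{small}
\limsup_{t\to\infty}\|(r,p)(t)\|_{\ell^\infty}<\delta ,
\end{equation}
as is the case whenever the data are small in $\ell^2$. Then there are $c>1$, times $t_k\to\infty$ and points $y_k\in\R$ with $|y_k|/t_k\to c$ such that
\[
\lim_{k\to\infty}\ \sup_{|n-y_k|\le L}\big|r_n(t_k)-R_c(n-y_k)\big|=0\qquad\text{for every $L>0$.}
\]
\end{theorem}

\begin{remark}
The sign condition cannot be dropped from Theorem~\ref{thm2}. For the Toda chain $V'(r)=(e^{2r}-1)/2$ with $p^0=0$ and $r_n^0\le0$, the Lax operator has no spectrum outside the free band, and by \cite{KT} no solitary wave appears. For that chain, conditions like \eqref{sign} are tied to the existence of eigenvalues by Case's sum rules; see Killip and Simon \cite{KS}.
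\end{remark}

\begin{remark}
The convergence in Theorem~\ref{thm2} is local and along a sequence. We do not prove convergence for all times, and we do not describe the part of the solution behind the wave.
\end{remark}

\begin{remark}
The chain has no continuous translation symmetry in space. It therefore lacks the conservation law which, in continuum models, is combined with the energy to show that a solitary wave persists. The difficulty is to exclude a wave which loses speed very slowly. We show that a leading wave is close to a solitary wave, and that whatever follows it can only push it forward.

Several tools are borrowed. The exponentially weighted functional is a lattice version of the one of Yordanov and Zhang \cite{YZ}, and its use with a convex pressure law follows the idea of Sideris \cite{S}. Weighted energy identities go back to Kato \cite{K83} and were used for chains in \cite{M1}. The scheme of a limit solution followed by a Liouville theorem is due to Martel and Merle \cite{MM}. For KdV solutions localized on both sides, a Liouville theorem was deduced from inverse scattering by Laurent and Martel \cite{LM}; ours allows growth on the left. The linear theory that we use is that of Pego and Weinstein \cite{PW}, and the quantity $\beta$ below is one of the symplectic pairings of \cite{FP2}.
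\end{remark}

\section{A Kato type lemma and a convexity lemma}\label{sec:lemmas}

The first lemma is an integral form of Kato's lemma \cite{K80}. It follows from \cite[Lemma 1]{LST} with $p=2$, $a=b=c=T_0=0$ and $A=B=1$.

\begin{lemma}\label{kato}
There is an absolute constant $C$ such that, if $E>0$ and $\Phi\in C([0,1])$ satisfies $\Phi(t)\ge E+\int_0^t(t-s)\Phi(s)^2ds$ on $[0,1]$, then $E\le C$.
\end{lemma}

In the second lemma, $z_i$ will be the position of a wave, $\beta_i$ will measure its excess speed, and $d_i$ will be its distance from the exact solitary waves.

\begin{lemma}\label{convex}
Let $C_0,C_1,\kappa>0$, $0<\theta<1$ and $A\ge C_0^2+1$. There are $M,\e_0>0$ with the following property. Let $z_i,\beta_i\in\R$ and $d_i\ge0$ for $l\le i\le m$, and let $\rho_i\ge d_i$ for $l\le i<m$. Suppose that all $|\beta_i|,d_i,\rho_i$ are at most $\e_0$ and that, for $l\le i<m$,
\begin{align}
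d_{i+1}&\le \tfrac12d_i+C_0|\beta_i|+C_1\rho_i^{1+\theta},\label{ra}\\
|z_{i+1}-z_i-2A\beta_i|&\le C_0d_i+C_1\rho_i^{1+\theta},\label{rb}\\
\beta_{i+1}-\beta_i&\ge\kappa\rho_i^2-C_1d_i^2 .\label{rc}
\end{align}
Put $b_i=\beta_i-Md_i^2$. Then
\[
\frac1{2C_0}\sum_{i=l}^{m-1}d_i-1\le
\begin{cases}
z_m-z_l&\text{if $b_l\ge0$,}\\
z_l-z_m&\text{if $b_m<0$.}
\end{cases}
\]
\end{lemma}

\begin{proof}
Take $M=2C_1$. By \eqref{ra} we have $d_{i+1}^2\le\frac12d_i^2+C\beta_i^2+C\rho_i^{2+2\theta}$. Also $\beta_i^2\le2b_i^2+C\rho_i^4$. So for small $\e_0$, \eqref{rc} gives
\begin{equation}\label{bi}
\Delta b_i:=b_{i+1}-b_i\ge\tfrac\kappa2\rho_i^2-Cb_i^2 .
\end{equation}
In particular $b_i\ge0$ implies $b_{i+1}\ge0$. Hence all $b_i$ are non-negative in the first case, and all are negative in the second.

Below, sums run over $l\le i<m$, $\Sigma:=\sum|b_i|$, and $o(1)$ refers to $\e_0\to0$, uniformly in $l$ and $m$. Let $s=(1+\theta)/2>1/2$ and choose $\gamma\in(0,1)$ with $\gamma':=\gamma s/(1-s)>1$. Set $B_i=|b_i|+|b_{i+1}|$ and $\Psi_i=|b_i|^{1-\gamma}\operatorname{sgn}b_i$. The increment $\Delta\Psi_i$ has the sign of $\Delta b_i$ and is comparable to $B_i^{-\gamma}\Delta b_i$. By \eqref{bi} and Young's inequality,
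\[
\rho_i^{2s}\le C(\Delta b_i)_+^s+CB_i^{2s}\le C(\Delta\Psi_i)_++CB_i^{\gamma'}+CB_i^{2s},
\qquad (\Delta\Psi_i)_-\le CB_i^{2-\gamma}.
\]
The sum of the $\Delta\Psi_i$ telescopes to $o(1)$, and all powers of $B_i$ in this display exceed $1$. Therefore
\[
\sum\rho_i^{1+\theta}\le o(1)(1+\Sigma).
\]
Since $|\beta_i-b_i|\le M\rho_i^{1+\theta}$, summation of \eqref{ra} and then of \eqref{rb} gives
\begin{gather*}
\sum d_i\le2C_0\Sigma+o(1)(1+\Sigma),\\
\Big|z_m-z_l-2A\sum b_i\Big|\le2C_0^2\Sigma+o(1)(1+\Sigma).
\end{gather*}
As $\sum b_i=\pm\Sigma$, we get $\pm(z_m-z_l)\ge2\Sigma-o(1)(1+\Sigma)$, and the claim follows.
\end{proof}

\section{Proof of the theorems}\label{sec:proof}

\subsection{Weighted energy estimates}

Put $w_{2n}=-p_n$, $w_{2n+1}=r_n$ and $f(r)=V'(r)-r$. Fix $\delta_0\in(0,1/8]$ such that $1\le f''\le4$ on $[-\delta_0,\delta_0]$. All solutions in this section satisfy $|w_j(t)|\le\delta_0$. The parameter $h\in(0,1/2]$ is small in terms of $V$. Until Subsection~\ref{sub:end}, the positive constants $C$ and $\kappa$ do not depend on $h$ or on the solution.

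Given $X\in\R$, we use the long wave variables
\[
\tau=\frac{h^3t}3,\qquad U_j=\frac{w_j}{h^2},\qquad x_j=h(j-2c_ht)-X=hj-\nu\tau-X,
\]
where $\nu=6h^{-2}+1$. Functions of $x$ are evaluated at $x_j(\tau)$. We write
\begin{gather*}
Dv_j=\frac{v_{j+1}-v_{j-1}}{2h},\qquad D_+v_j=\frac{v_{j+1}-v_j}h,\\
\la v\ra=h\sum_jv_j,\qquad \|v\|_a^2=\la e^{2ax}v^2\ra .
\end{gather*}
The sums over odd and even $j$ are denoted by $\la\cdot\ra_o$ and $\la\cdot\ra_e$. Let $\N(U)_j=h^{-4}f(h^2U_j)$ for odd $j$ and $\N(U)_j=0$ for even $j$. Then \eqref{fput} becomes
\begin{equation}\label{eqU}
\p_\tau U=-6h^{-2}DG,\qquad G=U+h^2\N(U).
\end{equation}
This is the case $F=\N(U)$ of the linear equation
\begin{equation}\label{lin}
\p_\tau v=-6h^{-2}Dv-6DF .
\end{equation}

For smooth $\psi$ let $\mathcal M_h\psi=6h^{-2}D\psi-\nu\psi'=\psi'''-\psi'+O(h^2)$, and set
\[
\mathcal Q_\psi(v)=\la(\mathcal M_h\psi)v^2\ra-3\la(D_+\psi)(D_+v)^2\ra .
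\]
We sum by parts and use $2v_jv_{j+1}=v_j^2+v_{j+1}^2-h^2(D_+v_j)^2$. For solutions of \eqref{lin} this gives
\begin{align}
\p_\tau\la\psi v\ra&=\la(\mathcal M_h\psi)v\ra+6\la(D\psi)F\ra,\label{weak}\\
\p_\tau\la\psi v^2\ra&=\mathcal Q_\psi(v)+12\la F\,D(\psi v)\ra.\label{quad}
\end{align}
The energy density is $\mathcal E_j=U_j^2$ for even $j$ and $\mathcal E_j=2h^{-4}V(h^2U_j)$ for odd $j$. The quantities $\mathcal E_j$, $U_j^2$ and $G_j^2$ are comparable, and $\p_\tau\mathcal E=2G\,\p_\tau U$. The same computation gives
\begin{equation}\label{energy}
\p_\tau\la\psi\mathcal E\ra=\mathcal Q_\psi(G)+\nu\la\psi'(G^2-\mathcal E)\ra
\le\mathcal Q_\psi(G)+C\la|\psi'|\,|U|^3\ra_o .
\end{equation}

For $-\infty\le\ell<\infty$, the triangle inequality yields
\[
\|1_{x\ge\ell}D_+v\|_a\ge h^{-1}(1-e^{-ah})\|1_{x\ge\ell}v\|_a .
\]
If $\psi=e^{2ax}$, then $\mathcal M_h\psi=(8a^3-2a+O(ah))\psi$ and $D_+\psi\ge2a\psi$. Since $8a^3-2a-6a^3=-2a(1-a^2)$, we obtain
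\begin{equation}\label{coer}
\mathcal Q_{e^{2ax}}(v)\le-\kappa_a\big(\|v\|_a^2+\|D_+v\|_a^2\big),\qquad 0<a\le\tfrac9{10}.
\end{equation}
The same holds with all sums restricted to $x\ge\ell$. By \eqref{quad}, with a smaller $\kappa_a$, solutions of \eqref{lin} satisfy
\begin{equation}\label{linest}
\p_\tau\|v\|_a^2+\kappa_a\big(\|v\|_a^2+\|D_+v\|_a^2\big)\le C_a\|F\|_a^2 .
\end{equation}
Finally, telescoping over each parity class gives, for $0<a,b\le1$,
\begin{equation}\label{sob}
\sup_j e^{(a+b)x_j}v_j^2\le C\|v\|_b\big(\|v\|_a+\|Dv\|_a\big).
\end{equation}
Note also that $\|Dv\|_a\le C\|D_+v\|_a$.

\begin{lemma}\label{tail}
There are $\eta,K_0>0$ with the following property. Let $U$ come from a localized solution, and suppose that $|U_j(\tau)|\le\eta$ whenever $0\le\tau\le T$ and $x_j(\tau)>0$. Then
\[
\|1_{x>0}U(T)\|_{9/10}\le K_0\big(1+\|U(0)\|_{9/10}\big).
\]
\end{lemma}

\begin{proof}
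Use \eqref{energy} with $\psi=\chi e^{9x/5}$, where $\chi$ is smooth and non-decreasing, $\chi=0$ on $x\le1$ and $\chi=1$ on $x\ge2$. Since $D_+\psi\ge0$, the sites with $x<3$ contribute at most $C$. On $x\ge3$ we use the restricted form of \eqref{coer}, which absorbs the cubic term when $\eta$ is small. Thus $\p_\tau\la\psi\mathcal E\ra\le-\kappa\la\psi\mathcal E\ra+C$.
\end{proof}

\subsection{The weighted functional and the Kato type lemma}

We next show that a bound ahead of the line $x=0$ implies a bound behind it.

\begin{definition}
A solution $U$ of \eqref{eqU}, bounded in $\ell^2$ on a time interval $J$, is confined if
\[
\|1_{x>0}U(\tau)\|_{3/4}\le2K_0\qquad\text{for $\tau\in J$},
\]
and either $J=\R$, or $J=[0,\infty)$ and
\begin{equation}\label{init}
\la e^{ax}|U(0)|\ra\le h^{-2}\exp(-ah^{-1/4})\qquad\text{for $0<a\le1$.}
\end{equation}
\end{definition}

Under \eqref{init}, the quantities $\la e^{ax}|U(0)|\ra$, $\|U(0)\|_a$ and $\|DU(0)\|_a$ are at most $C_ah$. We write the estimates of this subsection for $J=[0,\infty)$. For $J=\R$ one starts from a time $\tau_1$ and lets $\tau_1\to-\infty$. The initial terms then disappear, because for fixed $h$ they are bounded and they carry exponentially decaying factors.

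Let $U$ be confined and $0<\lambda\le1/2$. Put
\[
I=\la e^{\lambda x}U\ra_o,\qquad I_\pm=\la e^{\lambda x}U\ra_e\pm I,\qquad Y_\lambda=\la e^{\lambda x}U^2\ra_o .
\]
With $\lambda_h=h^{-1}\sinh(\lambda h)$ and $\mu_\pm=\lambda\nu\mp6h^{-2}\lambda_h$, equation \eqref{eqU} gives
\[
\p_\tau I_\pm=-\mu_\pm I_\pm+6\lambda_h\la e^{\lambda x}\N(U)\ra .
\]
Here $\lambda/2\le\mu_+\le\lambda$ and $\mu_-\ge12\lambda h^{-2}$. Thus $k(\sigma):=e^{-\mu_+\sigma}-e^{-\mu_-\sigma}$ is non-negative for $\sigma\ge0$, and $k(\sigma)\ge\kappa\lambda\sigma$ on $[0,3]$. On odd sites $\N(U)\ge U^2/2$. Hence, for $\tau\ge\tau_0\ge0$,
\begin{equation}\label{Iineq}
2I(\tau)\ge P_{\tau_0}(\tau)+3\lambda\int_{\tau_0}^\tau k(\tau-\sigma)Y_\lambda(\sigma)\,d\sigma,
\end{equation}
where
\[
P_{\tau_0}(\tau)=e^{-\mu_+\tau}I_+(0)-e^{-\mu_-\tau}I_-(0)+3\lambda\int_0^{\tau_0}k(\tau-\sigma)Y_\lambda(\sigma)\,d\sigma .
\]

\begin{lemma}\label{Pbound}
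For every $\tau_0\ge0$ we have $\min_{[\tau_0+1,\tau_0+2]}P_{\tau_0}\le C\lambda^{-3}$, with $C$ independent of $\lambda$.
\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality on $x\le0$ and on $x>0$ gives $I\le C\lambda^{-1/2}Y_\lambda^{1/2}+C'$. So $Y_\lambda\ge\kappa\lambda(I-C')_+^2$. Denote the minimum by $2(E+C')$; we may suppose $E>0$. On $[\tau_0+1,\tau_0+2]$, inequality \eqref{Iineq} gives $I-C'\ge E$, and then
\[
I(\tau)-C'\ge E+\kappa\lambda^3\int_{\tau_0+1}^\tau(\tau-\sigma)(I(\sigma)-C')^2d\sigma .
\]
Now apply Lemma~\ref{kato} to $\kappa\lambda^3(I-C')$.
\end{proof}

\begin{lemma}\label{apriori}
A confined solution satisfies, for $0<a\le3/4$ and $\tau\in J$,
\[
\|U(\tau)\|_a+\|DU(\tau)\|_a+\sup_je^{ax_j}|U_j(\tau)|\le C_a .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{Pbound}, the integral of $Y_\lambda$ over any unit interval is at most $C_\lambda$. Let $y=\la e^{2ax}\mathcal E\ra$ and $\mathcal D=y+\|D_+G\|_a^2$. H\"older's inequality gives $Y_a\le Cy^{1/4}Y_{2a/3}^{3/4}$. With \eqref{sob} we get
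\[
\la e^{2ax}|U|^3\ra_o\le C\sup(e^{ax}|G|)\,Y_a\le C\mathcal D^{1/4}y^{1/2}Y_{2a/3}^{3/4}.
\]
By \eqref{energy}, \eqref{coer} and Young's inequality,
\[
\p_\tau y+\kappa_a\mathcal D\le C_ay^{2/3}Y_{2a/3}.
\]
This implies a damped linear inequality for $y^{1/3}$, and $2a/3\le1/2$. So $y\le C_a$, and the integral of $\mathcal D$ over any unit interval is at most $C_a$. The latter bound also holds for $\|Z\|_a^2$, where $Z=DU$, because $|Z|\le2|DG|$.

The sequence $Z$ solves \eqref{lin} with $F=D\N(U)$, and $|F_j|\le C(|U_{j-1}|+|U_{j+1}|)|Z_j|$. By \eqref{sob},
\[
\|F\|_a^2\le C\|U\|_{a/4}^2\sup(e^{3ax/2}Z^2)\le C_a\|Z\|_{a/2}\big(\|Z\|_a+\|D_+Z\|_a\big).
\]
Hence \eqref{linest} gives $\p_\tau\|Z\|_a^2+\kappa_a\|Z\|_a^2\le C_a\|Z\|_{a/2}^2$, and so $\|Z\|_a\le C_a$. The pointwise bound follows from \eqref{sob}.
\end{proof}

\subsection{A Liouville theorem for the KdV limit}

\begin{lemma}\label{liouville}
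Let $u$ solve $u_\tau+u_{xxx}-u_x+3(u^2)_x=0$ in $\mathcal D'(\R^2)$. Suppose that $|u(\tau,x)|\le C_ae^{-ax}$ for every $a\in(0,3/4]$. Then $u=0$, or $u=Q(x-z)$ for some $z\in\R$.
\end{lemma}

\begin{proof}
\textit{Regularity.} Let $0<a<3/4$. After conjugation by $e^{ax}$, the symbol of $-\p_x^3+\p_x$ has real part $-a(1-a^2)-3a\xi^2$. Also $e^{ax}u^2=(e^{ax/2}u)^2$. If $e^{ax}u\in L^\infty_\tau H^s_x$ for all such $a$, Duhamel's formula therefore gives the same with $s+1/2$ in place of $s$. Starting from $s=0$, we find that $u$ is smooth and that all its derivatives are $O(e^{-x/2})$, uniformly in $\tau$.

\textit{The Marchenko kernel.} We use the dressing construction of \cite{ZS}. Put
\[
\mathcal L=\p_x^2+u,\qquad \mathcal B_0=4\p_x^3-\p_x,\qquad \mathcal B=\mathcal B_0+6u\p_x+3u_x .
\]
The equation says that $\p_\tau+\mathcal B$ commutes with $\mathcal L$. Let
\[
Wg(x)=g(x)+\int_x^\infty K(\tau,x,y)g(y)\,dy
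\]
be the transformation operator at $+\infty$, see \cite[Chapter 3]{Mar}. It satisfies $\mathcal LW=W\p_x^2$ and $u=2\frac d{dx}K(\tau,x,x)$. Its kernel solves a Volterra equation which involves $u$ only on $[x,\infty)$. For each $L$, the kernel and its derivatives are $O(e^{-(x+y)/4})$ on $y\ge x\ge-L$, uniformly in $\tau$. By the Neumann series, $W^{-1}$ has the same form and obeys the same bounds.

For $\xi>0$, the function $\phi=We^{-\xi x}$ is the solution of $\mathcal L\phi=\xi^2\phi$ asymptotic to $e^{-\xi x}$ at $+\infty$. The function $(\p_\tau+\mathcal B)\phi$ solves the same equation, so by its asymptotics it equals $(\xi-4\xi^3)\phi$. Thus $W_\tau+\mathcal BW-W\mathcal B_0$ annihilates every $e^{-\xi x}$. It vanishes by uniqueness of the Laplace transform.

Let $W^{-*}$ be the transpose of $W^{-1}$. It maps $C_c^\infty(\R)$ to smooth functions which vanish near $-\infty$ and decay exponentially at $+\infty$. So $\mathcal P=W^{-1}W^{-*}$ is defined on $C_c^\infty(\R)$, and $\int g\,\mathcal Pg=\int|W^{-*}g|^2\ge0$. Since $\mathcal L$ is symmetric and $\mathcal B$, $\mathcal B_0$ are skew,
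\[
[\p_x^2,\mathcal P]=0,\qquad \mathcal P_\tau+[\mathcal B_0,\mathcal P]=0 .
\]
The kernel of $\mathcal P-1$ is continuous, and it is $O(e^{-(x+y)/4})$ on $x,y\ge-L$. By the first identity it solves the wave equation in $(x,y)$, and by its decay it has the form $\Gamma(\tau,\frac{x+y}2)$. The second identity becomes
\begin{equation}\label{airy}
\Gamma_\tau+\Gamma_{sss}-\Gamma_s=0 .
\end{equation}
For $\chi\in C_c^\infty(\R)$, consider the mollification
\[
H(\tau,s)=\iint\Gamma\big(\tau,\tfrac{x+y}2\big)\chi(x-s)\chi(y-s)\,dx\,dy .
\]
It solves \eqref{airy}, and $H$ and its derivatives are $O(e^{-s/2})$ on each half-plane $s\ge-L$. The positivity of $\mathcal P$ gives
\begin{equation}\label{lower}
H\ge-\|\chi\|_{L^2}^2\qquad\text{on $\R^2$.}
\end{equation}

\textit{The kernel is stationary.} Let $\vartheta(\tau)$ be a Schwartz function whose Fourier transform is supported in a compact set $\Omega$. Consider the Banach space of bounded functions of $\tau$ with Fourier support in $\Omega$. On this space $\p_\tau$ is bounded, with spectrum in $i\Omega$. So $\mathbf H(s)=\vartheta*_\tau(H,H_s,H_{ss})$ solves a linear equation $\mathbf H'=\mathsf T\mathbf H$, where $\mathsf T$ is bounded and has spectrum in $\{\zeta:\zeta^3-\zeta\in-i\Omega\}$. Such $\zeta$ lie on the imaginary axis or on the hyperbola
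\[
(\operatorname{Re}\zeta)^2=1+3(\operatorname{Im}\zeta)^2,
\]
on which $\zeta^3-\zeta$ vanishes only at $\pm1$. As $\mathbf H$ decays exponentially at $+\infty$, it lies in the spectral subspace of the left branch. This has two consequences as $s\to-\infty$:
\begin{itemize}
\item[(i)] given $\e>0$, if $\Omega$ is a small enough neighbourhood of $0$, then $\|\mathbf H(s)\|\le Ce^{(1+\e)|s|}$;
\item[(ii)] if $0\notin\Omega$ and $\mathbf H\ne0$, then $\|\mathbf H(s)\|\ge\kappa e^{(1+\kappa)|s|}$ for some $\kappa>0$.
\end{itemize}
Use (i) with $\vartheta\ge0$ and $\vartheta\ge1$ on $[-1,1]$. In view of \eqref{lower},
\[
\sup_{\tau_0}\int_{\tau_0-1}^{\tau_0+1}|H(\tau,s)|\,d\tau\le C_\e e^{(1+\e)|s|}\qquad\text{for $s\le0$ and all $\e>0$.}
\]
After one more mollification in $s$, this bound also holds for $H_s$ and $H_{ss}$. By (ii), the Fourier transform of $H$ in $\tau$ is then supported at $0$. Being bounded in $\tau$, $H$ is independent of $\tau$. Since $\chi$ is arbitrary, $\Gamma$ is independent of $\tau$ too, and \eqref{airy} gives $\Gamma=\gamma e^{-s}$ with $\gamma\in\R$.

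The kernel of $W\mathcal P=W^{-*}$ vanishes for $y>x$. With $\Gamma=\gamma e^{-s}$, this yields
\[
(1+\gamma e^{-x})K(\tau,x,y)=-\gamma e^{-(x+y)/2}.
\]
Hence $\gamma\ge0$ and $u=2\p_x^2\log(1+\gamma e^{-x})$, which is $0$ or $Q(x-\log\gamma)$.
\end{proof}

To pass to the limit $h\to0$, we identify a sequence $v_j$ with the step function equal to $v_j$ on $[x_j,x_j+h)$.

\begin{lemma}\label{compact}
Let $0<a\le3/4$ and $h\to0$. Suppose that $v^h$ solves \eqref{lin} on a fixed compact interval, and that the initial norm $\|v^h\|_a$ and $\int\|F^h\|_a^2d\tau$ are bounded. Then, along a subsequence, $F^h\rightharpoonup F$, and $v^h\to v$ in $L^2_{loc}(d\tau\,dx)$ and weakly in $L^2(e^{2ax}dx)$ at each time. The limit is weakly continuous in time and solves $v_\tau+v_{xxx}-v_x+6F_x=0$.
\end{lemma}

\begin{proof}
By \eqref{linest}, $\sup_\tau\|v^h\|_a$ and $\int\|D_+v^h\|_a^2d\tau$ are bounded. So mollifying $v^h$ in $x$ at scale $\e$ changes it by $O(\e+h)$ in $L^2_{loc}$. By \eqref{weak}, the functions $\la\psi v^h\ra$ are equicontinuous for each $\psi\in C_c^\infty$. Convergence follows from the Arzel\`a--Ascoli theorem, and the equation follows from \eqref{weak}.
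\end{proof}

\subsection{Comparison with the solitary waves}

Fix $a_0=0.52$ and $a_1=0.56$, so that $1/2<a_0<a_1<1/\sqrt3$, and write $\|\cdot\|=\|\cdot\|_{a_1}$. Let $S$ be the function on the left of \eqref{FP}, and let $\mathsf A$ denote averaging over $[x-h,x+h]$. With $\N(S)=h^{-4}f(h^2S)$, the travelling wave equation integrates to
\begin{equation}\label{tw}
c_h^2S=\mathsf A^2\big(S+h^2\N(S)\big).
\end{equation}
Put $\widetilde S=c_h^{-1}\mathsf A(S+h^2\N(S))$. Define $S^z_j=S(x_j-z)$ for odd $j$ and $S_j^z=\widetilde S(x_j-z)$ for even $j$. Since $D=\p_x\mathsf A$, the sequence $S^z$ is an exact solution of \eqref{eqU}. We also set
\[
S^{-\infty}=0,\qquad G^z=S^z+h^2\N(S^z),\qquad \p S^z=-\p_zS^z .
\]

\begin{lemma}\label{wave}
As $h\to0$, $S$ and $\widetilde S$ converge to $Q$ uniformly, together with two derivatives. For small $h$, these functions and derivatives are bounded by $Ce^{-3|x|/4}$. Moreover $S'(x)\ge\kappa e^{2a_0x}$ for $x\le-L$, with $L$ independent of $h$.
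\end{lemma}

\begin{proof}
Since $(y/\sin y)^2\ge1+y^2/3$, equation \eqref{tw} gives $|\widehat S|\le3(1+\xi^2)^{-1}|\widehat{\N(S)}|$. So $S$ is bounded in $H^3$, and the convergence follows from \eqref{FP}.

Fix $L\ge2$ such that $q=\N(S)/S$ and $q=\N'(S)$ both satisfy $|q|\le1/50$ on $|x|\ge L-1$. Let $\mathcal Ty=c_h^2y-\mathsf A^2((1+h^2q)y)$. Suppose that $y(-\infty)=0$, that $y\ge0$ on $[-L,1-L]$ and that $\mathcal Ty\ge0$ on $x\le-L$. Then $y\ge0$ on $x\le-L$, because a negative minimum would force $c_h^2\le1+h^2/50$.

On $x\le-L$ we have $\mathcal Te^{\lambda x}=h^2\big(\frac{1-\lambda^2}3+\omega\big)e^{\lambda x}$ with $|\omega|\le1/50+O(h)$. Thus $e^{3x/4}$ is a strict supersolution and $e^{2a_0x}$ is a subsolution. Now $\mathcal TS=0$ for the first choice of $q$. For the second, $\mathcal TS'=0$ and $\mathcal TS''=h^2\mathsf A^2(\N''(S)S'^2)$. Comparison gives in turn the upper bounds for $|S|$, $|S'|$ and $|S''|$ on $x\le-L$. It also gives the lower bound for $S'$, since $Q'>0$ on $[-L,1-L]$. The upper bounds on $x\ge L$ follow by symmetry, and those for $\widetilde S$ from its definition.
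\end{proof}

It follows that $\|S^z\|$ is comparable to $e^{a_1z}$. It also follows that, for $z'$ in a bounded set and $-\infty\le z<\infty$,
\begin{equation}\label{bilip}
\|S^z-S^{z'}\|\ge\kappa\min\{1,|z-z'|\}.
\end{equation}
From now on, a confined solution on $[0,\infty)$ is extended by zero to $\tau<0$.

\begin{lemma}\label{approx}
Let $A,\e>0$, and let $h$ be small in terms of $A$ and $\e$. For every confined $U$ and every $\tau_0\in\R$ there is $z\in[-\infty,\infty)$ such that $\|U(\tau)-S^z(\tau)\|\le\e$ for $|\tau-\tau_0|\le A$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $h\to0$, and translate $\tau_0$ to $0$. The jump created by the extension is $O(h)$, so it does not affect Lemma~\ref{compact}. By Lemmas~\ref{apriori} and \ref{compact}, a subsequence converges in $L^2_{loc}(\R^2)$ to some $u$. Since half of the sites are odd, $\N(U)\rightharpoonup u^2/2$. By Lemma~\ref{liouville}, $u=Q(x-z)$, where $z=-\infty$ stands for $u=0$.

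Let $y=\|U-S^z\|^2$. The uniform bounds of Lemmas~\ref{apriori} and \ref{wave} give $\int_{-A-1}^Ay\,d\tau\to0$. By \eqref{linest} they also give $y(\tau)\le y(\sigma)+C(\tau-\sigma+h)$ for $\sigma<\tau$. Hence $y\to0$ uniformly on $[-A,A]$, which is a contradiction.
\end{proof}

\begin{lemma}\label{linear}
Let $z$ range over a bounded set. There is $C_2$ such that the following holds for every large $A$, when $h$ is small in terms of $A$. Let $v$ solve \eqref{lin} on $[\tau_0,\tau_0+A]$ with $F=\N'(S^z)v$. Put $d=\|v(\tau_0)\|$ and $\beta=\la G^zv\ra(\tau_0)$. Then there is $\zeta\in\R$ with
\[
|\zeta-2A\beta|\le C_2d,\qquad \|(v+\zeta\,\p S^z)(\tau_0+A)\|\le\tfrac12d+C_2|\beta| .
\]
\end{lemma}

\begin{proof}
Translating $x$ multiplies all norms by the same factor, which is bounded above and below. So we may take $z=0$, $\tau_0=0$ and $d=1$. Consider any sequence of such solutions with $h\to0$. They are bounded by \eqref{linest} and Gronwall's inequality. By Lemma~\ref{compact}, a subsequence converges to a solution $v_*$ of
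\[
\p_\tau v_*=\mathcal Av_*,\qquad \mathcal A=\p_x(-\p_x^2+1-6Q),
\]
with $\|v_*(0)\|\le1$, and $\beta\to\beta_*=\int Qv_*(0)$. By the Duhamel formula used in Lemma~\ref{liouville}, such weak solutions are unique, so $v_*(\tau)=e^{\tau\mathcal A}v_*(0)$.

We use the following theorem of Pego and Weinstein \cite[Sections 2--4]{PW}. In $L^2(e^{2ax}dx)$ with $0<a<1/\sqrt3$, zero is an isolated eigenvalue of $\mathcal A$. Its generalized eigenspace is spanned by $Q'$ and $\Lambda=Q+xQ'/2$, and $e^{\tau\mathcal A}$ decays exponentially on the spectral complement. Here $\mathcal AQ'=0$ and $\mathcal A\Lambda=-Q'$. Since $\int Qv_*$ is conserved and $\int Q\Lambda=1/2$, we get
\[
v_*(\tau)=(\gamma-2\beta_*\tau)Q'+2\beta_*\Lambda+O(e^{-\kappa\tau}),\qquad|\gamma|\le C .
\]

Let $\zeta=2A\beta_*-\gamma$. The sequence $\tilde v=v+\zeta\,\p S^0$ solves the same lattice equation as $v$, and its limit has norm at most $C|\beta_*|(1+A-\tau)+Ce^{-\kappa\tau}$. By \eqref{linest},
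\[
\|\tilde v(A)\|^2\le CA^2e^{-2\kappa A}+C\int_0^Ae^{-2\kappa(A-\tau)}\|S^0\tilde v\|^2d\tau .
\]
The decay of $S^0$ and the local strong convergence allow us to pass to the limit in the integral. This gives $\limsup\|\tilde v(A)\|\le C|\beta_*|+CAe^{-\kappa A}$, with $C$ independent of $A$. For large $A$ the last term is below $1/4$. Hence there is no sequence of counterexamples.
\end{proof}

The next result says that a confined solution which reaches the line $x=0$ cannot retreat from it in both time directions.

\begin{proposition}\label{rigid}
There is $h_0>0$, depending only on $V$, with the following property. Let $h\le h_0$ and let $U$ be confined. Suppose that $|U_j(\tau_*)|\ge\eta/2$ for some $\tau_*\in J$ and some $j$ with $-1\le x_j(\tau_*)\le0$. Then there are $\tau_k\in J$ with $|\tau_k|\to\infty$, and a bounded sequence $z_k$, such that $\|U(\tau_k)-S^{z_k}(\tau_k)\|\to0$.
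\end{proposition}

\begin{proof}
\textit{Setting.} By \eqref{sob} and Lemma~\ref{apriori} we have $\|U(\tau_*)\|\ge\kappa$, and $\|U(\tau)\|\le C$ for all $\tau$. So there is a constant $B$ such that, for small $\e$, the inequality $\|U(\tau)-S^z\|\le\e$ implies $z\le B$, and for $\tau=\tau_*$ it implies $|z|\le B$. We shall choose $A$ large, then $\e$ small, and then $h_0$ small.

Let $\tau_i=\tau_*+iA$. Let $z_i$ minimize $\|U(\tau_i)-S^z(\tau_i)\|$ over $|z|\le B+3$, let $d_i$ be the minimum, and put
\[
\beta_i=\la G^{z_i}(U-S^{z_i})\ra(\tau_i).
\]
Then $|\beta_i|\le Cd_i$. Call $i$ \emph{good} if $d_i\le\e$ and $|z_i|\le B+1$. By Lemma~\ref{approx}, the index $0$ is good.

Suppose that $i$ or $i+1$ is good. Lemma~\ref{approx} and \eqref{bilip} show that $[\tau_i,\tau_{i+1}]\subset J$, that $d_i,d_{i+1}\le\e$ and that $|z_i|,|z_{i+1}|\le B+2$. They also show that $v=U-S^{z_i}$ satisfies $\|v\|\le C\e$ on this interval. Put
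\[
Y(\tau)=\la e^{2a_0x}v^2\ra_o,\qquad \rho_i^2=d_i^2+\int_{\tau_i}^{\tau_{i+1}}Y\,d\tau .
\]
We have $\|v\|_a+\|Dv\|_a\le C_a$ for $0<a<3/4$. By H\"older's inequality, $\rho_i$ is therefore small when $\e$ is small. We now verify \eqref{ra}--\eqref{rc}.

\textit{Proof of \eqref{ra} and \eqref{rb}.} The sequence $v$ solves \eqref{lin} with $F=\N'(S^{z_i})v+\mathcal R$. The remainder $\mathcal R$ vanishes on even sites, and $v^2/2\le\mathcal R\le2v^2$ on odd sites. Let $\alpha=a_1-a_0$. We use \eqref{sob} and then interpolate between $\|v\|_{\alpha/2}$ and $\|v\|$. For some fixed $\theta\in(0,1)$ this gives
\[
\|\mathcal R\|^2\le4\sup(e^{2\alpha x}v^2)\,Y\le C\|v\|_\alpha Y\le C\|v\|^{2\theta}Y .
\]
By \eqref{linest} and Gronwall's inequality, $\sup\|v\|\le C_A\rho_i$ on $[\tau_i,\tau_{i+1}]$. Hence $\int\|\mathcal R\|^2d\tau\le C_A\rho_i^{2+2\theta}$. So $v$ differs by at most $C_A\rho_i^{1+\theta}$ from the solution of the linearized equation with the same value at $\tau_i$. In particular,
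\begin{equation}\label{vsup}
\sup_{[\tau_i,\tau_{i+1}]}\|v\|\le C_A(d_i+\rho_i^{1+\theta}).
\end{equation}
Take $\zeta$ from Lemma~\ref{linear}, so that $|\zeta|\le C_Ad_i$. Since $S^{z+\zeta}=S^z-\zeta\,\p S^z+O(\zeta^2)$ in norm,
\[
\|U(\tau_{i+1})-S^{z_i+\zeta}(\tau_{i+1})\|\le\tfrac12d_i+C_2|\beta_i|+C_A\rho_i^{1+\theta}.
\]
The left side is at least $d_{i+1}$. By \eqref{bilip} it is also at least $\kappa|z_{i+1}-z_i-\zeta|$. This proves \eqref{ra} and \eqref{rb}, with a constant $C_0$ that does not depend on $A$. We fix $A\ge C_0^2+1$, large enough for Lemma~\ref{linear}.

\textit{Proof of \eqref{rc}.} Write $z=z_i$. Both $U$ and $S^z$ solve \eqref{eqU}, the operator $D$ is skew, and $\p_\tau S^z=-\nu\,\p S^z$. This gives the exact identity
\[
\p_\tau\la G^zv\ra=-\big\la\p_\tau S^z\,\big[G-G^z-(1+h^2\N'(S^z))v\big]\big\ra
=\nu h^2\la S'(x-z)\mathcal R\ra_o .
\]
Here $6\le\nu h^2\le7$. Behind the wave, $S'$ is positive and is bounded below by Lemma~\ref{wave}. Therefore
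\begin{equation}\label{push}
\p_\tau\la G^zv\ra\ge\kappa Y-C\|v\|^2 .
\end{equation}
It remains to replace $z_i$ by $z_{i+1}$ at time $\tau_{i+1}$. Conservation of the energy of $S^z$ means that $\la G^z\p S^z\ra=0$ for every $z$. Hence
\[
\big|\p_z\la G^z(U-S^z)\ra\big|\le C\|U-S^z\| .
\]
By \eqref{rb} and \eqref{vsup}, the replacement costs at most $C_A(d_i+\rho_i^{1+\theta})^2$. We integrate \eqref{push}, use \eqref{vsup}, and absorb $\rho_i^{2+2\theta}$. This proves \eqref{rc}.

\textit{Conclusion.} Take $\e$ so small that Lemma~\ref{convex} applies, and let $b_i$ be as in that lemma. Suppose first that $b_0\ge0$. If $0,\dots,m-1$ are good, then
\[
B\ge z_m\ge z_0-1+\frac1{2C_0}\sum_{i=0}^{m-1}d_i ,
\]
so $m$ is good. By induction all $i\ge0$ are good, and $\sum_{i\ge0}d_i<\infty$. If $b_0<0$, the second case of the lemma shows in the same way that all $i\le0$ are good, that the corresponding $\tau_i$ lie in $J$, and that $\sum_{i<0}d_i<\infty$. In either case $d_i\to0$ in one direction.
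\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}\label{sub:end}

Let $\delta=\min\{\delta_0,\eta h_0^2\}$. Condition \eqref{sign} is preserved by the flow. After a translation in time we may therefore assume that $|w_j(t)|\le\delta$ for all $t\ge0$. The reflection $(r_n,p_n)\mapsto(r_{-n-1},-p_{-n})$ is a symmetry of \eqref{fput}, so we may also assume that
\begin{equation}\label{mass}
\sum_jw_j(0)=\sum_nr_n^0-\sum_np_n^0\ge0 .
\end{equation}
Constants may now depend on the solution, but not on $h$. Gronwall's inequality gives $\sum_je^{|j|/2}|w_j(t)|\le Ce^{Ct}$. So for a large constant $C_3$,
\begin{equation}\label{speed}
\sum_{|j|\ge C_3t}|w_j(s)|\le Ce^{-t}\qquad\text{for $0\le s\le t$.}
\end{equation}

\textit{Step 1: the strains carry a fixed part of the energy.} Let $E_0>0$ be the energy. Put $y_n(t)=\int_0^tp_n(s)\,ds$, so that $y_{n+1}-y_n=r_n-r_n^0$. Then
\[
\frac{d^2}{dt^2}\frac{\|y\|_{\ell^2}^2}2=\|p\|_{\ell^2}^2-\sum_n(r_n-r_n^0)V'(r_n)\ge E_0-C\|r\|_{\ell^2}^2 .
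\]
For $t\ge1$, \eqref{speed} gives $|y_n|\le\|r\|_{\ell^1}+\|r^0\|_{\ell^1}\le C\sqrt t\,\|r\|_{\ell^2}+C$. A second use of \eqref{speed} gives $\|y\|_{\ell^2}^2\le Ct^2\|r\|_{\ell^2}^2+Ct$. Hence
\[
E_0\le C\|r(t)\|_{\ell^2}^2+\frac Ct\int_0^t\|r\|_{\ell^2}^2ds+\frac Ct .
\]
Integration over $[T/2,T]$ yields
\begin{equation}\label{equi}
\int_0^T\|r\|_{\ell^2}^2dt\ge\kappa T\qquad\text{for large $T$.}
\end{equation}

\textit{Step 2: part of the solution is supersonic.} We claim that for some $c>1$,
\begin{equation}\label{super}
\limsup_{t\to\infty}\ \sup_{j\ge2ct}|w_j(t)|>0 .
\end{equation}
Suppose not. Then for every $h$,
\[
X_h:=\sup\{h(j-2c_ht):\ t\ge0,\ |w_j(t)|\ge\eta h^2\}<\infty .
\]
Take $X=\max\{X_h,h^{-1/4}\}$. For small $h$, condition \eqref{init} holds, and by Lemma~\ref{tail} the solution $U$ is confined on $[0,\infty)$. If $X=X_h$, Proposition~\ref{rigid} applies and gives \eqref{super} for $1<c<c_h$, against our assumption. So $X=h^{-1/4}$.

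We apply Lemma~\ref{Pbound} with $\lambda=h^{1/4}=1/X$ and $\tau_0=1$. By \eqref{mass},
\[
I_+(0)=e^{-1}h^{-1}\sum_je^{\lambda hj}w_j(0)\ge-C\lambda .
\]
Also $|I_-(0)|\le C/h$, $\mu_-\ge1/h$, and $k\ge\kappa$ on $[1,3]$. Put $T=1/(\lambda h)$, which is less than $3h^{-3}$. For $2\le\tau\le3$ we return to the original variables and use \eqref{speed} and \eqref{equi}:
\[
P_1(\tau)\ge-C+\kappa\lambda\int_0^T\sum_{j\ \mathrm{odd}}e^{\lambda h(j-2c_ht)}w_j(t)^2dt
\ge-C+\kappa\lambda T=-C+\frac\kappa h .
\]
Lemma~\ref{Pbound} bounds the minimum of $P_1$ over $[2,3]$ by $Ch^{-3/4}$. For small $h$ this is a contradiction, and \eqref{super} is proved.

\textit{Step 3: the speed of the front.} Let $c_*>1$ be the supremum of the speeds $c$ for which \eqref{super} holds. Lemma~\ref{tail} with $h=h_0$ and $X=0$ gives $c_*\le c_{h_0}$. So $c_*=c_h$ for some $h\le h_0$, which is fixed from now on. Put $h'=9h/10$ and
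\[
\xi(t)=\max\{j:\ |w_j(t)|\ge\eta h'^2\}-2c_*t,
\]
with $\max\emptyset=-\infty$. The function $\xi$ is upper semicontinuous. The definition of $c_*$ gives $\limsup_{t\to\infty}\xi(t)/t\le0$. If this inequality were strict, Lemma~\ref{tail} would apply for all times with some $h''\in[h',h)$ and a large $X$. That would give $c_*\le c_{h''}<c_*$. Hence $\limsup_{t\to\infty}\xi(t)/t=0$.

For $k\ge2$, choose $T_k\ge k$ such that $\xi(T_k)\ge-T_k/k^2$ and $\xi(t)\le(t+T_k)/k^2$ for all $t\ge0$. Let $s_k$ maximize $\xi(t)-|t-T_k|/k$. Then $s_k/T_k\to1$, $\xi(s_k)=o(s_k)$, and
\begin{equation}\label{touch}
\xi(t)\le\xi(s_k)+|t-s_k|/k\qquad\text{for all $t\ge0$.}
\end{equation}
Write the site which realizes $\xi(s_k)$ as $2n_k$ or $2n_k+1$. Then $n_k/s_k\to c_*$.

\textit{Step 4: the solitary wave.} By the Arzel\`a--Ascoli theorem, a subsequence of $w_{j+2n_k}(s_k+s)$ converges for each $j$, locally uniformly in $s$. The limit $\tilde w_j(s)$ solves the chain for all $s\in\R$ and is bounded in $\ell^2$. Moreover $|\tilde w_j(0)|\ge\eta h'^2\ge\eta h^2/2$ for $j=0$ or $j=1$.

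Fix $s\in\R$. By \eqref{touch}, for large $k$ we have $|w_j(t)|<\eta h'^2$ whenever $0\le t\le s_k+s$ and
\[
j>2n_k+2+2c_*s+2c_{h'}(t-s_k-s).
\]
Since $c_{h'}<c_*$, the value of the right side at $t=0$ tends to $+\infty$ with $k$. We apply Lemma~\ref{tail} with parameter $h'$ and with this line as $x=0$. The initial norm tends to $0$, so in the limit
\[
h'^{-3}\sum_{j>2+2c_*s}e^{\frac95h'(j-2-2c_*s)}\tilde w_j(s)^2\le K_0^2 .
\]
As $\frac95h'\ge\frac32h$ and $h'<h$, the solution $h^{-2}\tilde w$ is confined on $\R$, with parameter $h$ and $X=2h$.

Proposition~\ref{rigid} now gives times $\sigma_l$ and points $\tilde y_l$ such that, for every $L$,
\[
\sup_{|n-\tilde y_l|\le L}\big|\tilde w_{2n+1}(\sigma_l)-R_{c_*}(n-\tilde y_l)\big|\to0\qquad\text{as $l\to\infty$.}
\]
Let $k(l)$ tend to infinity sufficiently fast. The times $t_l=s_{k(l)}+\sigma_l$ and the points $y_l=n_{k(l)}+\tilde y_l$ then have the properties stated in Theorem~\ref{thm2}, with $c=c_*$. This proves Theorem~\ref{thm2}, and with it Theorem~\ref{thm1}. \qed

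\end{document}
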